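\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Facts}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\na}{\mathcal{A}_{\mathrm{na}}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\IA}{\operatorname{IA}(3)}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The power alternative for $\Out(\F)$}
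\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that any two outer automorphisms of a finitely generated free group have powers that either commute or generate a free group of rank two. This is the analog of a theorem of McCarthy and Ivanov for mapping class groups. The proof is a ping-pong argument relative to a free factor system, and makes no assumption on growth or irreducibility.
\end{abstract}
\maketitle

\section{Introduction}
Most theorems about subgroups of the \emph{outer automorphism group} $\Out(\F)$ of a free group $\F$ of finite rank have a model in the mapping class group of a surface. One of the oldest of these models has had no counterpart. Two elements $a,b$ of a group satisfy the \emph{power alternative} if, for some $N\geq1$, the elements $a^N$ and $b^N$ either commute or form a basis of a free subgroup. A group satisfies it if all pairs of its elements do. Mapping class groups have this property \cite{McC,Iva} (see also \cite{Kob}), while $\operatorname{GL}_3(\Z)$ does not, because it contains the Heisenberg group. The Tits alternative for $\Out(\F)$ \cite{BFH00,BFH04,BFH05} finds a free subgroup in $\la\phi,\psi\ra$ unless this group is virtually abelian, but it does not say that powers of $\phi$ and $\psi$ generate one.

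The power alternative is known for two fully irreducible outer automorphisms \cite{BFH97,KL}. Freeness has also been proved under independence hypotheses for Dehn twists \cite{CP}, for exponentially growing elements \cite{Gho}, and for elements supported on free factors \cite{Tay}. In \cite{Ber}, Bering states the general case as an open problem and solves it for two linearly growing elements. Hagen, Martin and Sartori \cite{HMS} prove the power alternative for free-by-cyclic groups. Our main result is the general case.

\begin{thmA}
For all $\phi,\psi\in\Out(\F)$ there is $N\geq1$ such that $\la\phi^N,\psi^N\ra$ is abelian or free of rank two.
\end{thmA}

The exponent we obtain depends on $\phi$ and $\psi$. In Bering's theorem it depends only on the rank of $\F$, and we do not prove such uniformity.

Induction on the rank reduces Theorem A to a pair that preserves a maximal free factor system $\A$ and commutes on it. Gupta \cite{Gup17,Gup18} showed how to do dynamics in this setting: once the lines carried by $\A$ are discarded, what remains is cocompact, and a fully irreducible element relative to $\A$ has north-south dynamics on a space of relative currents. Guerch \cite{Gue} extended this to relatively atoroidal elements. For us $\phi$ and $\psi$ may both be reducible and may both twist around subgroups in $\A$, which causes two difficulties. First, a long subword created by $\phi$ can be cancelled exactly by a power of $\psi$. Second, a single automorphism can create a long subword and remove it later. For instance, let
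$$\Phi(z)=z,\quad\Phi(y)=yz^2,\quad\Phi(s)=sz,\quad\Phi(t)=yt.$$
The word $sz^{-2m}\Phi^{-m}(t)$ begins with $s\ov yz^{2m-2}$. After $m$ iterations it is $sz^{-m}t$, and after $2m$ iterations it begins with $syz^{2m-2}$.

We use three ping-pong arguments. If there is exponential growth outside $\A$, we play with attracting laminations, following \cite{BFH00}; the new point is to control all large powers of the other element at once. Otherwise we play on a compact space of rays issuing from $\A$, which overcomes the first difficulty and works whenever the second is absent. When the second difficulty is present, iteration produces paths with many \emph{distinct} long subpaths in $\A$, such as the powers of $z$ in $\Phi^m(t)$. A large power can cancel only boundedly many of these. We show that this diversity moves up a chain of free factor systems, one step for each syllable of a word in $\phi$ and $\psi$, and is renewed at the top.

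As an application we extend the theorem on free-by-cyclic groups.

\begin{thmB}
The group $\Aut(\F)$ satisfies the power alternative. If $\F$ is non-abelian, $Q$ satisfies the power alternative, and $1\to\F\to E\to Q\to1$ is exact, then $E$ satisfies it as well.
\end{thmB}

\subsection*{Plan of the paper}
Section 2 collects the results that we quote. Section 3 describes limits of iterated paths, and Section 4 disposes of degenerate pairs. Sections 5, 6 and 7 contain the three ping-pong arguments. The theorems are proved in Section 8. The appendix treats two automorphisms whose outer classes commute.

\section{Preliminaries}
\subsection{Lines and laminations}
A \emph{line} is an $\F$-orbit of unordered pairs of distinct points of $\partial\F$. We realize it as a bi-infinite reduced path in a marked graph $G$, and often use the same letter for a lift to $\wt G$. A conjugacy class is identified with a circuit and with the corresponding periodic line. A line is a \emph{limit} of a sequence of paths or lines if each of its finite subpaths occurs in all but finitely many of them. It is a \emph{limit line} of the sequence if it is a limit of a subsequence. By bounded cancellation \cite{Coo} these notions do not depend on $G$.

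A \emph{lamination} is a non-empty closed set of lines, called its leaves. Every lamination contains a minimal one, and leaves of a minimal lamination are birecurrent. A lamination has \emph{finite type} if its birecurrent leaves have only finitely many different closures. For a ray $x$, let $\Omega(x)$ be the lamination of lines all of whose finite subpaths occur infinitely often in $x$.

\subsection{Free factor systems}
A \emph{factor} of a free factor system $\B$ is a subgroup representing one of its conjugacy classes. The minimal subtrees $\wt G_B\subset\wt G$ of distinct factors have uniformly bounded overlaps. An intersection of free factors equals a finite subintersection. It is therefore a free factor, and its boundary is the intersection of their boundaries. For $g\in\Out(\F)$, let $\B^g$ be the meet of the systems $g^k\B$, $k\in\Z$. This is the largest $g$-invariant system contained in $\B$.

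A system is \emph{sporadic} if it is $\{[A_1],[A_2]\}$ with $\F=A_1*A_2$, or $\{[A]\}$ with $\F=A*\Z$. The corresponding one-edge free splitting is invariant under the stabilizer of the system. When a system $\A$ is fixed, a line is \emph{peripheral} if it is carried by $\A$.

\subsection{Completely split train track maps}
Every element of $\Out(\F)$ has a power $g$ such that $g$ and $g^{-1}$ are forward rotationless; we then call $g$ \emph{rotationless}. Its restrictions to invariant free factors are rotationless. It is represented by a completely split train track map (CT) $f\colon G\to G$ in which a given invariant free factor system is realized by a core filtration element \cite{FH}. We write $f_\#$ for the tightened image, a dot for a splitting, and EG and NEG for exponentially and non-exponentially growing strata. The following facts are in \cite[\S4]{FH} and \cite[\S4.1]{BFH00}.

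\begin{fact}\label{F:CT}
\begin{enumerate}
\item If $\sigma$ is a circuit or a path with endpoints at vertices, then $f^k_\#(\sigma)$ is completely split for large $k$. The \emph{terms} of a complete splitting are edges of irreducible strata, indivisible Nielsen paths (INPs), exceptional paths, and connecting paths in zero strata.
\item An NEG stratum is a single edge $E$ with principal endpoints. Either $E$ is fixed, or $f(E)=E\cdot u$ with $u$ a non-trivial closed completely split path of lower height. If $u$ is a Nielsen path, then $E$ is \emph{linear} and the root $w$ of $u$ is its \emph{axis}.
\item Periodic Nielsen paths are Nielsen paths. INPs of NEG height and exceptional paths have the form $Ew^p\ov{E'}$, with $E,E'$ linear edges with axis $w$.
\item Principal vertices, and periodic directions at them, are fixed. A Nielsen path starting at a principal vertex ends at one. A vertex of an EG stratum $H_r$ that lies in a non-contractible component of $G_{r-1}$ is principal. A zero stratum is enveloped by an EG stratum and has no fixed vertex.
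\item If the highest stratum crossed by a path or line is an NEG edge $E$, then the path splits at the initial vertex of each crossing of $E$, and these crossings correspond bijectively to those of its image.
\end{enumerate}
\end{fact}

We call $g$ \emph{polynomial relative to} an invariant system $\A$ if all its attracting laminations are carried by $\A$. Then all strata above a filtration element realizing $\A$ are NEG.

\subsection{Weak attraction}
The attracting laminations of $g$ and $g^{-1}$ come in dual pairs $\Lambda^\pm$, carried by the same free factor systems. A generic leaf of $\Lambda^+$ is birecurrent and has a neighborhood $V$ such that the sets $g^k(V)$, $k\geq0$, form a nested neighborhood basis. A line is \emph{attracted} to $\Lambda^+$ if some iterate lies in $V$.

\begin{theorem}[{\cite[\S4.2, \S6]{BFH00}, \cite[Part III]{HM}}]\label{T:WA}
Let $g$ be rotationless. To $\Lambda^\pm$ is associated a malnormal finite family $\na$ of conjugacy classes of finitely generated subgroups, which carries no generic leaf of $\Lambda^\pm$.
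\begin{enumerate}[(a)]
\item A line not carried by $\na$ is attracted to $\Lambda^+$ by $g$ or to $\Lambda^-$ by $g^{-1}$. It is attracted to $\Lambda^+$ if its closure does not contain $\Lambda^-$, and symmetrically.
\item Suppose that $\Lambda^+$ belongs to the top stratum $H_r$ of a CT. Then $\na$ consists of the free factor system of $G_{r-1}$ and at most one further class, which is cyclic and $g$-invariant. A birecurrent line that is neither carried by $\na$ nor generic for $\Lambda^-$ is attracted to $\Lambda^+$.
\item In the situation of (b), a generic leaf of $\Lambda^+$ has a finite subpath containing an edge of $H_r$ such that every path containing this subpath splits at both ends of that edge.
\end{enumerate}
\end{theorem}

\subsection{Subgroups}
Let $\IA$ be the kernel of the action of $\Out(\F)$ on $H_1(\F;\Z/3)$. It is torsion-free.

\begin{theorem}\label{T:sub}
\begin{enumerate}[(a)]
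\item \cite{BFH00,BFH04,BFH05} Amenable subgroups of $\Out(\F)$, and hence of $\Aut(\F)$, are virtually abelian.
\item \cite{HM} A free factor system that is periodic under an element of $\IA$ is invariant, as is each of its conjugacy classes. If $H<\IA$ is finitely generated and $\A$ is a maximal proper $H$-invariant system that is not sporadic, then $H$ contains an element $\theta$ that is fully irreducible relative to $\A$.
\item \cite[\S13]{GH19}, \cite{GH22} Let $\A$ be non-sporadic and let $\theta$ be fully irreducible relative to $\A$. The trees dual to the non-peripheral attracting lamination $\Lambda_\theta^+$ are arational relative to $\A$, and projectively they form a finite-dimensional simplex. Hence a subgroup preserving $\A$ and $\Lambda^+_\theta$ virtually fixes the homothety class of an arational tree. Such a tree has trivial arc stabilizers.
\item \cite[\S6]{BGH} The subgroup of $\Out(\F)$ that acts on each factor of a non-sporadic $\A$ by conjugation acts amenably on the set of projective arational trees. In particular its point stabilizers are amenable.
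\item \cite[\S4]{GL15} Let $\mathcal P=\{[P_j]\}$ be a malnormal finite family of finitely generated subgroups relative to which $\F$ is freely indecomposable. A finite index subgroup of the stabilizer of $\mathcal P$ maps to the product of the groups $\Out(P_j)$, by restriction, and of finitely many mapping class groups of compact surfaces. The kernel is a group of twists of the JSJ splitting, and is abelian because centralizers in $\F$ are cyclic.
\end{enumerate}
\end{theorem}

We also use two results on the action of $\Phi\in\Aut(\F)$ on $\F\cup\partial\F$. There is $q\geq1$ such that every orbit of $\Phi^q$ converges \cite{LL}. A fixed point in $\partial\F\setminus\partial\operatorname{Fix}\Phi$ is attracting or repelling \cite{GJLL}.

\subsection{Ping-pong}
In proving the power alternative we may replace the two elements by powers at any time. The following observation will be used repeatedly.

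\begin{lemma}\label{L:product}
Suppose that a subgroup $\la a,b\ra$ of $\Out(\F)$ or $\Aut(\F)$ maps with solvable kernel to a finite product of groups, and that the images of $a,b$ in each factor satisfy the power alternative. Then so do $a,b$.
\end{lemma}
\begin{proof}
If some powers are a free basis in one factor, they are a free basis. Otherwise some powers generate a solvable group, and Theorem~\ref{T:sub}(a) applies.
\end{proof}

Given $N$, a \emph{$\phi$-syllable} is a non-zero power of $\phi^N$, and similarly for $\psi$.

\begin{lemma}\label{L:pingpong}
Let $\phi,\psi$ have infinite order. Let $c_0$ be a conjugacy class, and let $U_\phi,U_\psi$ be sets of conjugacy classes not containing $c_0$. Suppose that every $\phi$-syllable sends $c_0$ into $U_\phi$. Suppose also that for $g\in\{\phi,\psi\}$, $\gamma\in U_g$, and every alternating sequence of syllables $s_1,s_2,\dots$ not starting with a $g$-syllable, there is $k\geq1$ such that
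\begin{itemize}
\item $s_k\cdots s_1(\gamma)\in U_{g'}$, where $s_k$ is a $g'$-syllable, and
\item $s_j\cdots s_1(\gamma)\neq c_0$ for $j\leq k$.
\end{itemize}
Then $\phi^N,\psi^N$ form a free basis.
\end{lemma}
\begin{proof}
A relator would be conjugate to an alternating word of even length in which a $\phi$-syllable acts first. Apply its syllables periodically to $c_0$. By hypothesis $c_0$ never reappears, which is a contradiction.
\end{proof}

\section{Limit lines}
\begin{lemma}\label{L:ray}
Let $f$ be a CT and let $\tau$ be a path from a principal vertex to a vertex. Then $f^m_\#(\tau)$ is eventually constant or converges to a ray fixed by $f_\#$.
\end{lemma}
\begin{proof}
We may assume that $\tau$ is completely split and not a Nielsen path. Its first non-Nielsen term starts at a principal vertex, so it does not lie in a zero stratum. If it is $\ov E$ with $E$ a non-linear NEG edge, then the first non-Nielsen term of $f_\#(\tau)$ has lower height. So after iterating we may assume that this term is an NEG edge $E$, the inverse of a linear edge, an exceptional path, or an EG edge with fixed initial direction. Its iterates then converge to $E\,u\,f_\#(u)\cdots$, to $w^{\pm\infty}$, to $Ew^{\pm\infty}$, or to $\lim f^m_\#(E)$, respectively. These rays are fixed.
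\end{proof}

\begin{definition}
A \emph{drift family} of $g\in\Out(\F)$ is a set of words
$$\Theta^k\,b\,\Theta'^{-k}\in\Inn(\F)=\F,\qquad k\in\Z,$$
where $\Theta,\Theta'$ range over a finite set of representatives of $g$, and $b$ ranges over a finite symmetric subset of $\F$ containing $1$.
\end{definition}

The forward and backward iterates of a non-periodic circuit, or of a path with fixed endpoints, have all their limit lines among those of a drift family.

\begin{lemma}\label{L:limit}
\begin{enumerate}[(a)]
\item If $f$ is a CT and $\sigma$ is a non-periodic circuit, then every birecurrent limit line of $(f^m_\#(\sigma))_{m\geq0}$ is an axis or a generic leaf of an attracting lamination.
\item The birecurrent limit lines of a drift family of $g$ have finitely many closures, and each closure is $g$-periodic.
\item If $g$ is polynomial relative to $\A$, then every non-peripheral limit line of a drift family is $g$-periodic.
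\end{enumerate}
\end{lemma}
\begin{proof}
(a) We may assume that $\sigma$ is completely split, and we prove the statement for completely split paths as well, by induction on height. By birecurrence, the line $\ell$ is a limit line of the iterates of a single term. For a linear edge or an exceptional path, $\ell$ is the axis. For a non-linear NEG edge, the lengths of the paths $f^j_\#(u)$ tend to infinity, so $\ell$ is a limit line of these, and induction applies. Induction also applies to a path in a zero stratum. For an edge of an EG stratum $H_r$, the line $\ell$ is a leaf of the associated lamination. It is generic if it crosses $H_r$ \cite[\S3.1]{BFH00}. If it does not, it is a limit line of the iterates of one of the finitely many maximal subpaths in $G_{r-1}$ of images of edges of $H_r$, and induction applies again.

(b) Extend $\Theta$ to $\F*\la t\ra$ by $t\mapsto at$, where $a=\Theta\Theta'^{-1}$. Then $\Theta^k(bt)=(\Theta^kb\Theta'^{-k})\,t$. Apply (a) to CTs for a rotationless power of the extension and for its inverse, and to finitely many iterates of the circuit $bt$.

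(c) The extension has the same attracting laminations as $g$. So it suffices to show that a non-peripheral limit line $\ell$ of $f^m_\#(\sigma)$ is fixed, when $\sigma$ is completely split and the strata above $\A$ are NEG. Let $E$ be the highest edge of $\ell$, and let $o$ be the initial vertex of a crossing of $E$. For each $k$, the line $\ell_k$ with $f^k_\#(\ell_k)=\ell$ is a limit line of the same height. It splits at a corresponding vertex $o_k$.

Approximate $\ell_k$ near $o_k$ by iterates of $\sigma$. If $o_k$ is interior to a term infinitely often, this term is $E'w^p\ov{E''}$ with $E$ in $w$. As $\ell_k$ does not cross the higher edges $E',E''$, it is the axis $w$, and we are done. Otherwise each side of $\ell$ at $o$ is a limit of paths $f^k_\#(\rho)$, where $\rho$ is a concatenation of terms of iterates of $\sigma$. All such terms are forward iterates of finitely many terms. By Lemma~\ref{L:ray}, applied to the first non-Nielsen term of $\rho$, the path $f^k_\#(\rho)$ is a Nielsen path or begins with $L_k$ edges of a fixed ray, where $L_k\to\infty$ independently of $\rho$. Thus each side of $\ell$ is a limit of fixed rays and Nielsen paths, and so is fixed.
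\end{proof}

\section{Degenerate pairs}
In Sections 4--7 the pair $\phi,\psi$ satisfies the following hypothesis.
\begin{itemize}
\item[$(*)$] The elements $\phi,\psi\in\IA$ are non-trivial and rotationless. The system $\A$, possibly empty, is a maximal proper free factor system invariant under $H=\la\phi,\psi\ra$. The restrictions of $\phi$ and $\psi$ to $\Out(A)$ commute for every factor $A$ of $\A$.
\end{itemize}
By Theorem~\ref{T:sub}(b), this persists when $\phi,\psi$ are replaced by powers. The pair is \emph{degenerate} if $\A$ is sporadic, or if some lamination of finite type with a non-peripheral leaf is periodic under both $\phi$ and $\psi$.

\begin{proposition}\label{P:degenerate}
A degenerate pair satisfies the power alternative.
\end{proposition}
\begin{proof}
Suppose that $\A$ is sporadic. Choose the representatives that fix a given oriented edge of the invariant Bass--Serre tree, and restrict them to the stabilizers $A_1,A_2$ of its endpoints. This defines a homomorphism $H\to\Aut(A_1)\times\Aut(A_2)$ with abelian kernel. In each factor the outer classes commute, so Proposition~\ref{P:commuting} of the appendix and Lemma~\ref{L:product} apply.

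Now let $\A$ be non-sporadic. After taking powers, $H$ preserves a lamination $\Lambda$ as in the definition. Let $\theta\in H$ be rotationless and fully irreducible relative to $\A$, with lamination pair $\Lambda^\pm_\theta$ and associated family $\na$.

If some leaf of $\Lambda$ is not carried by $\na$, then $\Lambda$ contains $\Lambda^+_\theta$ or $\Lambda^-_\theta$. Since $\Lambda$ has finite type, this lamination has a finite $H$-orbit. By Theorem~\ref{T:sub}(c), a finite index subgroup of $H$ fixes a projective arational tree. Its commutator subgroup acts by conjugation on the factors of $\A$, so it is amenable by Theorem~\ref{T:sub}(d). Hence $H$ is virtually abelian.

Otherwise $\na=\A\cup\{[\la\rho\ra]\}$, and $\rho$ is the only non-peripheral leaf of $\Lambda$. So $H$ preserves $\na$. By maximality of $\A$, no proper free factor system carries $\na$. We conclude by Theorem~\ref{T:sub}(e), Lemma~\ref{L:product}, and the power alternative for mapping class groups. For a non-orientable surface, the latter follows by lifting to the orientation cover.
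\end{proof}

\section{Ping-pong with laminations}
We first show that a long piece of a recurrent line cannot be cancelled from outside by iterating an automorphism, unless the closure of the line is periodic. For this we study how a ray leaves an invariant free factor.

\begin{lemma}\label{L:EGray}
Let $\theta$ be rotationless and fully irreducible relative to a non-sporadic system $\B$. Let $B$ be a factor of $\B$ and let $y\in\partial\F\setminus\partial B$. After possibly replacing $\theta$ by $\theta^{-1}$, the following holds. Let $f$ be a CT realizing $\B$, with top stratum $H_r$. Let $\Gamma$ be the component of the preimage of $G_{r-1}$ stabilized by $B$, and let $\tilde f$ preserve $\Gamma$. There are $k\geq0$, a neighborhood $U$ of $y$, and a path $\tau$ in $\wt G$ such that:
\begin{enumerate}[(a)]
\item $\tau$ starts at a lift of a fixed vertex, and the number of edges of $H_r$ in its iterates tends to infinity;
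\item for all $y'\in U$ and $m\geq k$, the ray from $\Gamma$ to $\tilde f^m(y')$ begins with $\tilde f^{m-k}_\#(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A line from $\partial B$ to $y$ is not carried by $\na$, so we may assume that it is attracted to $\Lambda_\theta^+$. By Theorem~\ref{T:WA}(c), for some $k$ the ray from $\Gamma$ to $\tilde f^k(y)$ splits at both ends of an edge of $H_r$. By bounded cancellation, the rays to $\tilde f^k(y')$ split in the same way for $y'$ near $y$. Iterate further, increasing $k$, until the image of the finite initial part that ends with this edge is completely split. Let $\tau$ be this image with its initial terms in $G_{r-1}$ removed. It starts with an edge or an INP of height $r$, at a vertex that is fixed by Facts~\ref{F:CT}(4). All its iterates start with edges of $H_r$.
\end{proof}

\begin{lemma}\label{L:exit}
Let $g\in\IA$ be rotationless and let $B$ be a factor of a maximal proper $g$-invariant system. Let $\Psi$ be a representative with $\Psi(B)=B$. Use a basis of $\F$ extending one of $B$, and let $\pi(y)$ be the longest prefix in $B$ of $y\in\F\cup(\partial\F\setminus\partial B)$. There is a drift family such that, for all $y$ and all $m\geq0$, the element
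$$\pi(y)^{-1}\,\Psi^{-m}\bigl(\pi(\Psi^my)\bigr)$$
is a product of at most five of its words.
\end{lemma}
\begin{proof}
The element is trivial for $y\in B$. A point $y\in\F\setminus B$ can be replaced by any point of $y\,\partial B$ without changing $\pi(\Psi^my)$. So let $y\in\partial\F\setminus\partial B$.

The set $Y=\{y\in\partial\F\setminus\partial B:\pi(y)=1\}$ is compact. Call an open set $U$ \emph{forward} if there is $\Theta\in\Inn(B)\Psi$ such that $\pi(\Theta^ky)$ is bounded for $y\in U$ and $k\geq0$. Define \emph{backward} sets using $k\leq0$. Every point of $Y$ lies in a forward or a backward set. Indeed, if the system is sporadic, the point lies beyond an edge of the invariant splitting at the vertex fixed by $B$, and we take $\Theta$ fixing that edge. Otherwise apply Lemma~\ref{L:EGray}, take the representative fixing the initial vertex of $\tau$, and conjugate it by $\Psi^{\mp k}$. Fix a finite cover of $Y$ by such sets.

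Put $y_t=\pi(\Psi^ty)^{-1}\Psi^ty\in Y$ and $x_t=\Psi^{-t}(\pi(\Psi^ty))$. Then $x_t^{-1}x_s=\Psi^{-s}(\pi(\Psi^{s-t}y_t))$. Suppose that $y_t$ lies in a forward set of the cover and $s\geq t$, or in a backward set and $s\leq t$. Then $\pi(\Psi^{s-t}y_t)=(\Psi^{s-t}\Theta^{t-s})\,b$ with $b$ bounded, so that
$$x_t^{-1}x_s=(\Psi^{-t}\Theta^t)(\Theta^{-s}b\Psi^s).$$
By compactness of $Y$, we also have $x_{t-1}^{-1}x_t=\Psi^{-t}b\Psi^t$ with $b$ bounded. Let $t$ be the first time in $[0,m]$ at which $y_t$ lies in a forward set of the cover. Then $y_{t-1}$ lies in a backward set, and we pass from $x_0$ to $x_m$ through $x_{t-1}$ and $x_t$. If $t=0$, or if there is no such time, one step suffices.
\end{proof}

\begin{proposition}\label{P:stable}
Let $g\in\IA$ be rotationless and preserve $\A$. Let $\ell$ be a non-peripheral birecurrent line whose closure is not $g$-periodic, and let $\omega$ be a finite subpath of $\ell$. There is a finite subpath $\lambda$ of $\ell$ for which one of the following holds. Here $\gamma_j$ is any sequence of lines containing $\lambda$, and $m_j\to+\infty$.
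\begin{enumerate}[(a)]
\item There is an attracting lamination of $g$, not carried by $\A$, whose generic leaves are always limits of $g^{m_j}(\gamma_j)$.
\item There is a circuit $c$, containing $\omega$ and not $g$-periodic, such that every limit of $g^{m_j}(c)$ is a limit of $g^{m_j}(\gamma_j)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a CT $f$ realizing $\A$, and let $r$ be the height of $\ell$. Let $C$ be the fundamental group of the component of $G_r$ containing $\ell$, based at a fixed vertex, and let $\Psi$ be the corresponding representative of $g$. Choose $\F=C_0>C_1>\dots>C_s=C$ such that each $C_{i+1}$ is a factor of a maximal proper invariant system of $C_i$. All the $C_i$ are $\Psi$-invariant. Work in the Cayley tree of a basis adapted to this chain, and lift $\ell$ to the subtree of $C$.

Let $[y,y']$, with $y,y'\in C_i\cup\partial C_i$, contain a long segment of $\ell$. Apply Lemma~\ref{L:exit} to $C_{i+1}<C_i$ and put $x=\Psi^{-m}(\pi(\Psi^my))$, or $x=y$ if $y\in\partial C_{i+1}$. Define $x'$ similarly. If $x\neq x'$, then $[\Psi^my,\Psi^my']$ contains $[\Psi^mx,\Psi^mx']$. The segment of $\ell$ lies in $[x,x']$, except for an initial and a terminal part, each covered by five words of a fixed drift family. By Lemma~\ref{L:limit}(b), some subword of $\ell$ occurs in no word of this family. So the lost parts contain boundedly many disjoint copies of that subword.

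Repeat this $s$ times. By birecurrence, for every finite subpath $\lambda_0$ of $\ell$ there is $\lambda$ with the following property. If $\gamma$ contains $\lambda$ and $m\geq0$, there is a path $\sigma$ in $G_r$ containing $\lambda_0$ such that $f^m_\#(\gamma)$ contains $f^m_\#(\sigma)$, up to uniformly bounded pieces at its ends. It remains to choose $\lambda_0$ and treat such paths $\sigma$.

If $H_r$ is EG, then $\ell$ is attracted to its lamination, by Theorem~\ref{T:WA}(b) applied to $C$. By Theorem~\ref{T:WA}(c) and bounded cancellation, if $\lambda_0$ is long then a fixed iterate of every $\sigma$ has an edge of $H_r$ as a piece of a splitting. This gives (a).

If $H_r$ is an NEG edge, Facts~\ref{F:CT}(5) splits $\ell$ into closed paths $\beta_i$, $i\in\Z$. Some $\beta_i$ is not a Nielsen path, since $\ell$ is not fixed, and so its iterates grow. By recurrence, there are $a<b$ and $d\geq1$ such that $\beta_{a+i}=\beta_{b+i}$ for $|i|\leq d$, there are growing pieces among these for both signs of $i$, and $c=\beta_a\cdots\beta_{b-1}$ contains $\omega$. Then $c$ is a circuit that splits into these pieces, and every limit of $f^{m_j}_\#(c)$ is a limit of $f^{m_j}_\#(\beta_{a-d}\cdots\beta_{b+d})$. Taking $\lambda_0=\beta_{a-d-1}\cdots\beta_{b+d+1}$ gives (b).
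\end{proof}

\begin{proposition}\label{P:EG}
Let $\phi,\psi$ be non-degenerate. If $\A=\emptyset$, or if one of $\phi,\psi$ is not polynomial relative to $\A$, then $\phi^N,\psi^N$ form a free basis for some $N$.
\end{proposition}
\begin{proof}
For $g\in\{\phi,\psi\}$, let $\mathcal L(g)$ be the finite set of attracting laminations of $g^{\pm1}$ that are not carried by $\A$. If $\A=\emptyset$, add the axes of chosen CTs for $g^{\pm1}$. We may assume that $\mathcal L(\phi)\neq\emptyset$. These laminations have finite type by Lemma~\ref{L:limit}. So no member of $\mathcal L(\phi)$ is $\psi$-periodic, and vice versa.

For each $\Lambda\in\mathcal L(\phi)$, apply Proposition~\ref{P:stable} to a generic leaf and to both $\psi$ and $\psi^{-1}$. If $\A\neq\emptyset$, choose $\omega$ so that it lies in no line carried by the family $\na$ of $\Lambda$. Do the same with $\phi$ and $\psi$ exchanged. We obtain subpaths $\lambda_\Lambda$ and finitely many circuits $c$. Let $U_g$ be the set of conjugacy classes containing some $\lambda_\Lambda$ with $\Lambda\in\mathcal L(g)$.

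Choose $c_0$ as follows. If $\A=\emptyset$, it is not $\phi$-periodic. If $\A\ne\emptyset$, it is not carried by the family $\na$ of a chosen member of $\mathcal L(\phi)$. In both cases it is not one of the axes, nor one of the finitely many periodic limit lines of the iterates of the circuits $c$. Lengthen the $\lambda_\Lambda$ so that $c_0\notin U_\phi\cup U_\psi$. Then $\phi^m(c_0)\in U_\phi$ for large $|m|$, by Lemma~\ref{L:limit}(a) or Theorem~\ref{T:WA}(a).

We check the other hypothesis of Lemma~\ref{L:pingpong} for $\gamma\supset\lambda_\Lambda$ with $\Lambda\in\mathcal L(\phi)$; the other case is symmetric. In case (a) of Proposition~\ref{P:stable}, we have $\psi^m(\gamma)\in U_\psi$ for all large $m$ of the relevant sign, uniformly in $\gamma$. The same is true in case (b) if $\A=\emptyset$, because the closure of each limit line of $\psi^m(c)$ contains a member of $\mathcal L(\psi)$.

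It remains to treat case (b) with $\A\neq\emptyset$. The class $c$ is not carried by $\na$. This remains true in a characteristic finite quotient of $\F$ \cite{RZ}. So there is $q$ such that $\psi^m(c)$ is not carried by $\na$ whenever $q$ divides $m$. By malnormality, $\psi^m(c)$ then has a subpath of bounded length that lies in no line carried by $\na$.

Consider any sequences $\gamma_j\supset\lambda_\Lambda$, $m_j\in q\Z$ of the relevant sign, and $n_j\in\Z$, with $|m_j|,|n_j|\to\infty$. Along a subsequence, $\psi^{m_j}(c)$ has a limit $\ell'$ not carried by $\na$, and $\ell'$ is also a limit of $\psi^{m_j}(\gamma_j)$. In particular $\psi^{m_j}(\gamma_j)\neq c_0$ for large $j$. By Lemma~\ref{L:limit}(b), the closure of $\ell'$ contains neither $\Lambda$ nor its dual, since these are not $\psi$-periodic. So $\ell'$ is attracted to one of them by $\phi$ and to the other by $\phi^{-1}$. Attracting neighborhoods are open, so $\phi^{n_j}\psi^{m_j}(\gamma_j)\in U_\phi$ for large $j$. Hence Lemma~\ref{L:pingpong} applies, with $k\leq2$, when $N$ is a large multiple of all the numbers $q$.
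\end{proof}

\section{Relative rays}
Let $g\in\IA$ be rotationless and polynomial relative to a non-empty proper system $\mathcal C$. In this section we will take $\mathcal C=\A$, and in the next one $\mathcal C$ will be larger. Let $f\colon G\to G$ be a CT in which a core filtration element $K$ realizes $\mathcal C$.

Edges outside $K$ are \emph{outer}; each is an NEG stratum. An \emph{angle} of a path is a maximal subpath in $K$. The \emph{core} of a path is obtained by deleting its initial and terminal angles. Let $T$ be the tree obtained from $\wt G$ by collapsing each component of the preimage of $K$. A lift $\tilde f$ permutes the vertices of $T$.

If $\sigma$ has fixed endpoints, let $f^{-m}_\#(\sigma)$ be the unique path with the same endpoints whose image under $f^m_\#$ is $\sigma$. An outer edge $E$ is \emph{drifting} if $f(E)=E\cdot u$ with $u\not\subset K$. The paths $f_\#^{-m}(E)$, for $E$ drifting and $m\geq0$, are the \emph{backward tiles}. A drifting edge is \emph{wild} if the paths $f^m_\#(E)$, $m\geq0$, have unbounded angles.

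\subsection{The space of rays}
Let $A$ be a factor of $\mathcal C$. Let $X_A$ be the quotient of $A\backslash(\partial\F\setminus\partial A)$ in which the boundary of every other factor is collapsed to a point. Thus $X_A$ is obtained from the relative boundary used in \cite{GH19} by removing the point fixed by $A$ and dividing by $A$. It is compact and metrizable, and the stabilizer of $\mathcal C$ in $\IA$ acts on it.

A \emph{segment} is a finite path that starts in $K$ and begins and ends with outer edges. Points of $X_A$ correspond to paths of two kinds that start with an outer edge at the component of $K$ for $A$: rays that cross infinitely many outer edges, and segments that end in $K$. A basic neighborhood of a ray is given by an initial segment. A basic neighborhood of a segment $x$ consists of $x$ and the paths that begin with $x$ followed by a long angle.

A segment $\tau$ is \emph{inert} if the core of $f_\#(\tau)$ is $\tau$. By bounded cancellation, a limit of inert segments with lengths tending to infinity is a fixed point of $g$ in $X_A$.

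\begin{lemma}\label{L:segment}
Let $\tau$ be a segment.
\begin{enumerate}[(a)]
\item There is an oriented outer edge $e$ such that, for large $m$, the path $f^m_\#(\tau)$ begins with $\alpha_me$, where $\alpha_m\subset K$. Moreover $\alpha_{m+1}$ is the tightening of $f(\alpha_m)\,b_e$, where $b_e$ depends only on $e$.
\item If $\tau$ is not inert, the cores of $f^m_\#(\tau)$ have lengths tending to infinity and converge to a fixed point of $g$ in $X_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the first term not contained in $K$ of a completely split iterate. If it is the inverse of a drifting edge, then in the next iterate the corresponding term has lower height. So eventually this term begins with a fixed outer direction, or it is $\ov E$ with $f(E)=E\cdot u$ and $u\subset K$. This proves (a), with $b_e$ trivial or equal to $\ov u$.

For large $m$, the part of $f^m_\#(\tau)$ after $\alpha_m$ is therefore $\epsilon\,f_\#^{m-k}(\tau')$. Here $\epsilon$ is trivial or $\ov E$, and $\tau'$ is a path, independent of $m$, that starts at a principal vertex. By Lemma~\ref{L:ray}, this part is eventually constant or converges to a ray that represents a fixed point of $X_A$. If the lengths of the cores do not tend to infinity, it follows that some core is inert. Then $\tau$ is inert, because $g$ permutes the $A$-orbits of vertices of $T$.
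\end{proof}

\subsection{Cancellation}
Fix $m\geq0$ and a path $\sigma$ in $\wt G$, finite or infinite. A vertex $q$ of $\sigma$ \emph{survives} if the image of $\tilde f^m(q)$ in $T$ lies on the image of $\tilde f^m_\#(\sigma)$.

\begin{lemma}\label{L:erosion}
A subpath of $\sigma$ with no surviving vertex is covered by at most $2r$ lifts of backward tiles, where $r$ is the number of outer edges of $G$.
\end{lemma}
\begin{proof}
We use induction on the height of $\sigma$, adding two tiles for each outer edge. If $\sigma$ lies over $K$, all vertices survive. Otherwise let $E$ be its highest edge. The initial vertex of each crossing of $E$ survives. So the given subpath $\rho$ lies in a maximal subpath $[p,q]$ of lower height.

Suppose that $p$ is the terminal vertex of a lift $\wt E$ crossed by $\sigma$. The path $\tilde f^m_\#(\sigma)$ crosses the first edge of $\tilde f^m(\wt E)$. Let $p'$ be the vertex over the terminal vertex of $E$ that $\tilde f^m$ sends to the terminal vertex of this first edge. Then $[p,p']$ has lower height, and $\wt E\,[p,p']$ is a lift of $f^{-m}_\#(E)$. In all other cases put $p'=p$. Define $q'$ in the same way.

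Now $\tilde f_\#^m[p',q']\subset\tilde f^m_\#(\sigma)$, so the induction hypothesis applies to $\rho\cap[p',q']$. The rest of $\rho$ lies in $[p,p']\cup[q,q']$. If $E$ is drifting, these lie in two backward tiles. If it is not, each of them projects to a single surviving vertex of $T$, and so misses $\rho$.
\end{proof}

\begin{lemma}\label{L:bounded}
Let $\sigma$ be a circuit not contained in $K$, or a path with fixed endpoints. If the angles of $f^m_\#(\sigma)$ are bounded for $m\geq0$, then they are bounded for $m\leq0$.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is completely split, and we use induction on height. Tightening a concatenation of boundedly many paths with bounded angles gives a path with bounded angles. So it suffices to treat one term not contained in $K$, or one maximal concatenation of terms in $K$. The latter has bounded iterates, so it is a Nielsen path. The claim is clear for Nielsen paths. It is also clear for linear edges and exceptional paths, whose axes cannot lie in $K$.

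There remains a non-linear edge $E$ with $f(E)=E\cdot u$, where necessarily $u\not\subset K$. By induction the paths $f^{-i}_\#(u)$ have bounded angles. Let $\tilde f$ fix the initial vertex of a lift of $E$, and let $E'$ be the highest edge of $u$. In the component of the preimage of the filtration element of $E'$ that contains the lift $\tilde u$, collapse all lower edges. The map $\tilde f$ induces an isometry of the resulting tree. This isometry is hyperbolic, since $u\,f_\#(u)\cdots$ is reduced and crosses $E'$ infinitely often. Hence each vertex of the tree meets boundedly many of the paths $\tilde f^{-i}_\#(\tilde u)$. These paths cover the lift of $f_\#^{-m}(E)$ apart from its first edge. So each of its angles is covered by boundedly many bounded angles.
\end{proof}

\subsection{Ping-pong with rays}
\begin{proposition}\label{P:tame}
Let $\phi,\psi$ be non-degenerate and polynomial relative to $\A\neq\emptyset$. Suppose that $\phi^{\pm1}$ and $\psi^{\pm1}$ have CTs realizing $\A$ with no wild edges. Then $\phi^N,\psi^N$ form a free basis for some $N$.
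\end{proposition}
\begin{proof}
Let $Z_\phi,Z_\psi\subset X_A$ be the fixed sets, for a factor $A$ of $\A$. They are closed, and non-empty by Lemma~\ref{L:segment}. We first show that they are disjoint. A common point $x$ is fixed by a rotationless $\theta\in H$ that is fully irreducible relative to $\A$. By Lemma~\ref{L:EGray}, it is a ray crossing infinitely many outer edges, and is the limit of the iterates of a finite path under $\theta$ or $\theta^{-1}$. So $\Omega(x)$ has a non-peripheral leaf, and it has finite type by Lemma~\ref{L:limit}. It is also $H$-invariant, contrary to non-degeneracy.

Let $f$ be the CT for $\phi$. We claim that every $x\in Z_\psi$ has a neighborhood $U$ such that $\phi^m(U)$ converges uniformly to a finite subset of $Z_\phi$ as $m\to+\infty$. By Lemma~\ref{L:bounded}, the backward tiles have bounded angles.

Suppose that $x$ is a segment. It is not inert. A long angle cannot be covered by $2r$ backward tiles. So by Lemma~\ref{L:erosion}, the endpoint of $x$ in $T$ survives in every path of a small neighborhood of $x$, for every $m$. The image of each such path therefore begins with the core of $f^m_\#(x)$, and Lemma~\ref{L:segment}(b) proves the claim.

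Suppose that $x$ is a ray. Only finitely many of its initial segments are inert. Beyond these, there is a finite subpath of $x$ that cannot be covered by $2r$ backward tiles. For otherwise every minimal lamination in $\Omega(x)$ would consist of limit lines of backward tiles. There would then be finitely many of these laminations, each $\phi$-periodic and not carried by $\A$. They are permuted by $\psi$, which contradicts non-degeneracy. Let $U$ consist of the paths that follow $x$ past this finite subpath. For each $m$ and each path in $U$, a vertex of the subpath survives. So the image begins with the core of $f^m_\#(\tau)$, for one of finitely many non-inert segments $\tau$. Again Lemma~\ref{L:segment}(b) proves the claim.

The same claim holds for $\phi^{-1}$, and with $\phi,\psi$ exchanged. By compactness there are disjoint neighborhoods $V_\phi$ of $Z_\phi$ and $V_\psi$ of $Z_\psi$ such that $\phi^m(V_\psi)\subset V_\phi$ and $\psi^m(V_\phi)\subset V_\psi$ for all large $|m|$. The classical ping-pong lemma finishes the proof.
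\end{proof}

\section{Diversity}
It remains to treat wild edges, which occur in the example of the introduction.

\begin{definition}
Let $\B$ be a free factor system and let $\gamma,\ell$ be lines in $\wt G$. Consider the compact intervals $\gamma\cap\wt G_B$, for $B$ a factor of $\B$, that lie in the interior of $\gamma\cap\ell$. A sequence of pairs $(\gamma_j,\ell_j)$ is \emph{$\B$-diverse} if the number of $\F$-orbits of these intervals tends to infinity.
\end{definition}

This notion does not depend on $G$. Indeed, a change of marked graph alters the endpoints of each long interval by a bounded amount, and only boundedly many long intervals come close to the ends of $\gamma\cap\ell$.

\begin{proposition}\label{P:transport}
Let $g\in\IA$ be rotationless and polynomial relative to $\A\neq\emptyset$, and let $\B$ be a proper system containing $\A$. Suppose that $(\gamma_j,\ell_j)$ is $\B^g$-diverse, that each $\ell_j$ is carried by $\B$, and that $|m_j|\to\infty$. Then $(g^{m_j}\gamma_j,\,g^{m_j}\ell_j)$ is $\B$-diverse.
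\end{proposition}
\begin{proof}
We may assume that $m_j>0$. Use the notation of Section 6 with $\mathcal C=\B^g$. We start with three estimates, in which $B$ is a factor of $\B$.

\emph{(i) If an angle of a path in $\wt G_B$ is longer than a constant $D_0$, then the corresponding factor of $\mathcal C$ is contained in $B$.} This holds because the subtrees of distinct factors of $\B$ have bounded overlaps.

\emph{(ii) If $A<B$ is a factor of $\mathcal C$, then the image $X_{A,B}$ of $\partial B\setminus\partial A$ in $X_A$ contains no fixed point of $g$.} Otherwise a representative $\Theta$ with $\Theta(A)=A$ would fix a point of $\partial B\setminus\partial A$, or preserve a second factor of $\mathcal C$ inside $B$. Both are impossible, since $\bigcap_k\Theta^k(B)=A$. The set $X_{A,B}$ is closed, and there are finitely many pairs $A<B$ up to conjugacy. So there is $D_1$ such that inert segments in $\wt G_B$ starting at $\wt G_A$ have length at most $D_1$.

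\emph{(iii) There is $D_2$ such that, for every $m$ and every line, each subpath that lies in $\wt G_B$ and crosses $D_2$ outer edges has a surviving vertex.} If not, Lemma~\ref{L:erosion} gives a limit line of backward tiles that is carried by $\B$ but not by $\mathcal C$. By Lemma~\ref{L:limit}(c) this line is $g$-periodic. So the smallest system containing $\A$ and carrying the line is $g$-periodic, hence $g$-invariant, and hence contained in $\mathcal C$. This is a contradiction.

Write $\gamma,\ell,m$ for $\gamma_j,\ell_j,m_j$, and let $\ell\subset\wt G_B$. Let $a$ be an angle of $\gamma\cap\ell$ with more than $D_1+D_2+1$ outer edges of $\gamma\cap\ell$ on each side. By (iii), on each side of $a$ there is a surviving vertex of $\gamma$ at a distance in $T$ between $D_1+1$ and $D_1+D_2+1$. Let $\sigma$ be the core of the path joining these two vertices. The image in $T$ of $\tilde f^m_\#(\gamma)$ contains that of $\tilde f^m_\#(\sigma)$.

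Consider a path $\ov{\tau'}\,a'\,\tau$, where $\tau,\tau'$ are segments and $a'$ is an angle. Let $e,\alpha_m$ and $e',\alpha'_m$ be given by Lemma~\ref{L:segment}(a) for $\tau$ and $\tau'$. For large $m$, the images of $\tau'$ and $\tau$ in $T$ can overlap only if $e=e'$ and the path
\begin{equation}\label{E:angle}
\ov{\alpha'_m}\;f^m(a')\;\alpha_m
\end{equation}
tightens to a point. If $e=e'$, the class of this loop at time $m+1$ is conjugate to the image of its class at time $m$. So there are a time and a threshold, depending only on $\tau$ and $\tau'$, such that if $a'$ is longer than the threshold then there is no overlap after that time. We take all thresholds larger than $D_0$.

Cut $\sigma$ at all its non-trivial angles. As long as some cut angle is no longer than the threshold of the two adjacent pieces, merge it with them. There are boundedly many merges, so all pieces have uniformly bounded length. If $a$ is longer than a uniform constant, it is never merged. Thus for $m$ larger than a uniform constant, the image of $\sigma$ in $T$ is the concatenation of the images of the pieces. In particular $\tilde f^m_\#(\gamma)$ has an angle $a^*$ at the image of $a$. It is given by \eqref{E:angle}, with $a'=a$ and with $\tau,\tau'$ the pieces adjacent to $a$. These pieces belong to a fixed finite set. For given $m$, the path $a^*$ therefore determines the path $a$ in $G$ up to boundedly many possibilities.

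Each of $\tau,\tau'$ is longer than $D_1$ or ends at an angle longer than $D_0$. By (i) and (ii), neither is inert. Let $A$ be the factor of $\mathcal C$ at $a^*$, and let $B^*$ be the factor of $\B$ containing it. By Lemma~\ref{L:segment}(b) and (ii), the cores of the images of $\tau$ and $\tau'$ converge to points outside $X_{A,B^*}$. So, for uniformly large $m$, they leave $\wt G_{B^*}$ within a bounded distance of $a^*$. Hence $\tilde f^m_\#(\gamma)\cap\wt G_{B^*}$ is the angle $a^*$ extended by bounded paths at both ends. Its orbit determines $a$ up to boundedly many possibilities.

Call an angle $a$ \emph{good} if it is long enough, and far enough from the ends of $\gamma\cap\ell$, for this argument to apply. By diversity the number of distinct good angles tends to infinity, and so does the number of orbits of the resulting intervals. Finally, the same argument applies to $\ell$ in place of $\gamma$. So the images of both lines in $T$ pass through the images of all good angles. All but boundedly many of the intervals therefore lie in the interior of $\tilde f^m_\#(\gamma)\cap\tilde f^m_\#(\ell)$.
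\end{proof}

\begin{proposition}\label{P:wild}
Let $\phi,\psi$ satisfy $(*)$ and be polynomial relative to $\A\neq\emptyset$. If a CT for $\phi$ realizing $\A$ has a wild edge, then $\phi^N,\psi^N$ form a free basis for some $N$.
\end{proposition}
\begin{proof}
Let $f$ be this CT and let $E$ be its highest wild edge, with $f(E)=E\cdot u$. A wild edge is not linear. By Facts~\ref{F:CT}(3) and induction on height, no periodic Nielsen path and no exceptional path crosses $E$. If the image of another edge crossed $E$, it would therefore have $E$ or $\ov E$ as a term, and that edge would be wild and higher than $E$. So the complement of $E$ is $f$-invariant. Let $\B_0$ be its free factor system. It is proper, contains $\A$, and is $\phi$-invariant.

\smallskip\noindent\emph{Step 1: dynamics beyond $E$.}
Let $\tilde f$ fix the initial vertex of a lift $\wt E$, and let $\Phi$ be the corresponding automorphism. Let $Y\subset\partial\F$ be the set of endpoints of rays that begin with $\wt E$. It is open, closed and $\Phi$-invariant. No vertex beyond $\wt E$ is $\tilde f$-periodic, since no periodic Nielsen path crosses $E$.

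Let $E'$ be the highest edge of $u$; it is outer. Suppose that $y\in Y$ is periodic. If the ray to $y$ crossed $E$ again, the initial vertex of the first such crossing would be periodic, by Facts~\ref{F:CT}(5). Applying the same argument to the remaining edges in decreasing order, we see that after $\wt E$ the ray crosses no edge higher than $E'$. As in Lemma~\ref{L:bounded}, $\tilde f$ acts hyperbolically on the tree obtained by collapsing the edges below $E'$. So $Y$ contains exactly two periodic points $P,R$, the ends of the axis of this isometry.

Neither point lies in the boundary of the fixed subgroup of a power of $\Phi$, since that would give periodic vertices beyond $\wt E$. By the results of \cite{GJLL,LL} quoted in Section 2, one of them is attracting, the other is repelling, and $\Phi$ has uniform north-south dynamics on $Y$.

Let $\ell$ be the line from $R$ to $P$. It is $\phi$-invariant, and it is carried by $\B_0$ but not by $\A$. Let $q$ be the initial vertex of a lift of $E'$ in $\ell$. The vertices $\tilde f^j(q)$, $j\in\Z$, cut $\ell$ into closed paths $f^j_\#(v)$. Either all of these begin with $E'$ or all end with $\ov{E'}$, so they are the circuits $\phi^j(v)$. Since $E$ is wild, their angles are unbounded for $j\geq0$. By Lemma~\ref{L:bounded}, applied to a CT for $\phi^{-1}$, they are also unbounded for $j\leq0$. So both ends of $\ell$ contain arbitrarily long angles.

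If a free factor $B$ has one of $P,R$ in its boundary, then it has both. Indeed, the point then lies in the boundary of the $\Phi$-invariant free factor $\bigcap_k\Phi^k(B)$. This factor is not cyclic, because the ends of $\ell$ are not eventually periodic. So its boundary contains a point of $Y\setminus\{P,R\}$, whose orbit accumulates at both $P$ and $R$.

\smallskip\noindent\emph{Step 2: a chain of free factor systems.}
Define $\B_{s+1}=\B_s^\psi$ for $s$ even and $\B_{s+1}=\B_s^\phi$ for $s$ odd. Then $\B_s$ is $\phi$-invariant for $s$ even and $\psi$-invariant for $s$ odd. This descending chain stabilizes at a proper $H$-invariant system containing $\A$, and hence at $\A$. Let $i$ be the largest index such that $\B_i$ carries $\ell$. Since $\ell$ is $\phi$-invariant, $i$ is even.

Let $Y_L\subset Y$ consist of the points whose ray agrees for $L$ edges with the ray to $P$ or the ray to $R$. Call a line \emph{$L$-marked} if it has a lift that crosses $\wt E$ and has an endpoint in $Y_L$.

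Let $\gamma_j$ be $L_j$-marked, with $L_j\to\infty$, and take such lifts. By Step 1, each end of $\ell$ contains arbitrarily long angles, and neither end lies in the boundary of a factor of $\B_{i+1}$. So $(\gamma_j,\ell)$ is $\B_{i+1}$-diverse.

Let $h_j$ be an alternating product of $i+1$ powers of $\psi$ and $\phi$, beginning and ending with $\psi$, whose exponents tend to infinity in absolute value. Apply Proposition~\ref{P:transport} once for each of these powers. Before the $s$-th step, the pair is $\B_{i+2-s}$-diverse and its second line is carried by $\B_{i+1-s}$. After this step the pair is $\B_{i+1-s}$-diverse. If $s\leq i$, its second line is then carried by $\B_{i-s}$, because that system is invariant under the element just applied. We conclude that
\begin{equation}\label{E:top}
(h_j\gamma_j,\,h_j\ell)\text{ is }\B_0\text{-diverse.}
\end{equation}
Moreover, at each of these steps the image of $\gamma_j$ differs from any given conjugacy class once $j$ is large.

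\smallskip\noindent\emph{Step 3: renewal.}
We claim that for $L$ and $N$ large, the following holds for every $L$-marked line $\gamma$ and every alternating product $h$ of $i+1$ syllables beginning with $\psi$: the line $h(\gamma)$ has a lift that crosses $\wt E$ and has an endpoint in $Y\setminus Y_L$.

Otherwise there are $\gamma_j,L_j,h_j$ as in Step 2 such that, at every crossing of $E$ by $h_j(\gamma_j)$, the corresponding endpoint lies in $Y_{L_j}$. By \eqref{E:top}, the intersection $h_j\gamma_j\cap h_j\ell$ contains a crossing of $E$ whose distance from its ends tends to infinity. Hence $h_j(\ell)$ is $L'_j$-marked, with $L_j'\to\infty$. The words $h_j^{-1}$ have the same form as the words $h_j$. So we may apply \eqref{E:top} to the marked lines $h_j(\ell)$ and the words $h_j^{-1}$. This shows that $\ell$ meets the subtrees of the factors of $\B_0$ in infinitely many orbits of compact intervals. That is impossible, because $\ell$ is carried by $\B_0$. The claim follows.

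Let $c_0$ be a circuit crossing $E$. Take $L$ and $N$ so large that the claim holds, that $c_0$ is not $L$-marked, and that $c_0$ is not among the $i+1$ successive images of an $L$-marked line. Increase $N$ so that $\Phi^m(Y\setminus Y_L)\subset Y_L$ for $|m|\geq N$. Let $U_\phi$ be the set of $L$-marked classes and let $U_\psi=\emptyset$. Every $\phi$-syllable sends $c_0$ into $U_\phi$. By the claim, any $i+2$ alternating syllables beginning with $\psi$ send $U_\phi$ into itself. Lemma~\ref{L:pingpong} applies.
\end{proof}

\section{The power alternative}
\begin{thmA}
For all $\phi,\psi\in\Out(\F)$ there is $N\geq1$ such that $\la\phi^N,\psi^N\ra$ is abelian or free of rank two.
\end{thmA}
\begin{proof}
We use induction on the rank; the case of rank one is trivial. After taking powers, $\phi$ and $\psi$ are rotationless and lie in $\IA$, and we may assume that neither is trivial. Let $\A$ be a maximal proper free factor system invariant under both. If powers of their restrictions to some factor of $\A$ form a free basis, we are done. Otherwise, by induction, $(*)$ holds after taking further powers.

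Degenerate pairs are covered by Proposition~\ref{P:degenerate}. For a non-degenerate pair, Proposition~\ref{P:EG} applies unless $\A\neq\emptyset$ and both elements are polynomial relative to $\A$. In that case choose CTs realizing $\A$ for $\phi^{\pm1}$ and $\psi^{\pm1}$. If none of them has a wild edge, apply Proposition~\ref{P:tame}. Otherwise rename the elements and apply Proposition~\ref{P:wild}.
\end{proof}

\begin{proof}[Proof of Theorem B]
The power alternative passes to subgroups and to finite direct products. The group $\Aut(\F)$ embeds in $\Out(\F*\Z)$. Since a non-abelian $\F$ has trivial center, $E$ embeds in $\Aut(\F)\times Q$.
\end{proof}

\section{Appendix}
\subsection{Automorphisms with commuting outer classes}
The following statement was used in Proposition~\ref{P:degenerate}. Its proof depends only on Section 2. For actions on simplicial trees, closely related arguments appear in \cite{HMS}.

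\begin{proposition}\label{P:commuting}
If $\Phi,\Psi\in\Aut(\F)$ have commuting images in $\Out(\F)$, then they satisfy the power alternative.
\end{proposition}
\begin{proof}
We use induction on the rank, and may assume that $\F$ is non-abelian. After taking powers, the two outer classes generate an abelian group $Q<\IA$. Consider a maximal proper $Q$-invariant free factor system. If it is sporadic, let $T$ be the invariant splitting. Otherwise $Q$ contains a relatively fully irreducible element and preserves its attracting lamination. Then Theorem~\ref{T:sub}(c) gives, after taking powers, a projectively invariant arational tree $T$.

In both cases $\F$ acts minimally on $T$ with trivial arc stabilizers, and $\la\Inn(\F),\Phi,\Psi\ra$ acts by homotheties. Point stabilizers have smaller rank than $\F$, and there are finitely many $\F$-orbits of directions at branch points \cite{GL95,GJLL}. Let $\widehat T$ be the union of the metric completion of $T$ and its ends. It is compact and Hausdorff in the observers' topology \cite{CHL}.

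After taking powers, each $g\in\{\Phi,\Psi\}$ is a square, preserves each orbit of directions at branch points, and fixes all its periodic elements in $\F$. We claim that a $g$-periodic direction $d$ at a fixed point $p$ is then fixed. If $p$ is not a branch point and $g$ swaps two directions at $p$, then $p$ is the only fixed point of $g$. So it is fixed by a square root of $g$, which is absurd. If $p$ is a branch point, choose $a\in\F$ such that $g'=a^{-1}g$ fixes $d$, and suppose that $g^kd=d$. Directions have trivial stabilizer in $\F$, so $g^k=g'^k$. Thus $a$ commutes with $g^k$, and hence with $g$. Then $a^k=1$, so $g=g'$. This proves the claim.

Let $x\in\widehat T$ be a point not fixed by $g$. There are two possibilities.
\begin{itemize}
\item The point $x$ lies in a non-periodic direction at a fixed point $p$. The iterates of this direction converge uniformly to $p$.
\item The point $x$ projects to an invariant open arc along which $g$ moves every point. This arc is the axis of an isometry, or the invariant ray in a fixed direction at the center of a homothety. The forward and backward iterates of a neighborhood of $x$ converge uniformly to its ends.
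\end{itemize}
So the iterates of any compact set disjoint from the fixed set of $g$ converge uniformly to that fixed set. If $\Phi$ and $\Psi$ have no common fixed point in $\widehat T$, ping-pong shows that large powers of them form a free basis.

Suppose that they fix a common point, with stabilizer $B$ in $\F$. The commutator subgroup of $\la\Phi,\Psi\ra$ lies in $B$. If $B$ is abelian, as it is when the point is an end, then $\la\Phi,\Psi\ra$ is solvable and we are done. Otherwise $B$ has smaller rank, and the restrictions of $\Phi,\Psi$ to $B$ have commuting outer classes. The kernel of the restriction map meets $\Inn(\F)$ trivially, so it is abelian. We conclude by induction and Lemma~\ref{L:product}.
\end{proof}

\end{document}
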